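# Domain decomposition preconditioning with absorption for general linear systems on planar and minor-free graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper analyses the cost of solving a linear system whose graph is planar or, more generally, excludes a fixed minor. The matrix may be indefinite or non-Hermitian, and the degrees of the graph may be unbounded. For $n$ unknowns and condition number $\kappa$, nested dissection costs $n^{\omega/2}$ operations, where $\omega$ is the exponent of matrix multiplication, and Krylov methods cost $n\kappa$. We prove that, up to logarithmic factors, $n\kappa^{\gamma}$ operations suffice, where $\gamma=(\omega-2)/(\omega-1)$. Thus $\gamma=1/2$ with classical matrix multiplication, and $\gamma<0.272$ with fast multiplication. For positive-definite planar systems the exponent is $\gamma/2$. The preconditioner adds absorption to the matrix, cuts a random set of edges, and imposes an algebraic impedance condition on the cut. We also prove that lowering either exponent would give an algorithm for dense systems that beats both Krylov methods and matrix inversion by a polynomial factor.

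## 1. Introduction

A sparse system with a planar graph can be solved by elimination, at a cost that grows superlinearly with its size, or by iteration, at a cost that grows with its condition number. Faster hybrid methods exist for special classes of matrices. For a general matrix, however, the best guarantee known to us is the smaller of these two classical costs, and the question is whether one can do better.

We answer this question with an idea from wave propagation. Bonazzoli, Dolean, Graham, Spence and Tournier [7] precondition the time-harmonic Maxwell equations by applying domain decomposition to a problem with added absorption. Their theory rests on the fact that absorption makes an indefinite problem coercive, and that every subproblem inherits this coercivity. We show that this mechanism needs neither a differential equation nor a mesh.

### 1.1. The linear systems

We say that a complex matrix *lives on* a graph $G$ with block size $b$ if its rows and columns can be assigned to vertices of $G$ so that:

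- each vertex carries at most $b$ rows and $b$ columns, and
- an entry is nonzero only if its row and column lie at equal or adjacent vertices.

For Hermitian and coercive matrices (see §2.2), row $i$ and column $i$ are assigned to the same vertex. We fix $b\ge1$ and $t\geq 3$, and assume that $G$ has no $K_t$ minor. Planar graphs satisfy this with $t=5$. All norms are Euclidean.

**Problem 1.1.** Given such a graph $G$ with $n$ vertices, a square matrix $A$ living on $G$, a number $\kappa$ with $\|A\|\le1$ and $\|A^{-1}\|\le\kappa$, a vector $f$, and $0<\epsilon<1$, find $x$ with
$$\|x-A^{-1}f\|\le\epsilon\,\|A^{-1}f\|.$$

We count operations in exact arithmetic, including the work on the graph. We fix $\omega\in(2,3]$ such that matrices of order $m$ can be multiplied in $O(m^\omega)$ operations; $\omega=2.372$ is admissible by [1]. Throughout,
$$\gamma:=\frac{\omega-2}{\omega-1}.$$

### 1.2. Absorption as a preconditioning strategy

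Let $A$ be Hermitian, let $A_\xi:=A-\mathrm i\xi I$ with $\xi>0$, and let $B^{-1}$ approximate $A_\xi^{-1}$. Since
$$B^{-1}A=(B^{-1}A_\xi)(A_\xi^{-1}A),$$
the analysis splits, as in [7, §1.2], into showing that

(i) $A_\xi^{-1}A$ is well conditioned, and

(ii) $B^{-1}A_\xi$ is close to the identity.

Property (i) favours small $\xi$ and Property (ii) favours large $\xi$. The aim in [7] is a bounded iteration count, and a gap remains there between the two ranges of $\xi$.

Our aim is the total cost, so we can accept a gap and pay for it. Property (i) holds with condition number $1+\xi\kappa$. For any $D\geq1$, we obtain Property (ii) with $\xi\approx1/D$, using a preconditioner that costs about $nD^{\omega-2}$ to build and about $n$ to apply. The total cost is then about $nD^{\omega-2}+n\kappa/D$, and balancing these terms gives $n\kappa^\gamma$.

### 1.3. Previous results on Problem 1.1

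George [16] introduced nested dissection for grids, and Lipton, Rose and Tarjan [21] extended it to positive-definite planar systems. Alon and Yuster [2] treated arbitrary nonsingular matrices and minor-free graphs. Once the separators are known, the cost is $O(n^{\omega/2})$.

The conjugate gradient (CG) method needs $O(\kappa\log(2/\epsilon))$ iterations on the normal equations to reduce the residual by $\epsilon$. For positive-definite matrices, $\kappa$ is replaced by $\sqrt\kappa$ [24].

Better bounds use additional structure. Examples are diagonally dominant matrices [25] and the stiffness matrices of well-shaped trusses [9, 19]. The truss algorithms also combine nested dissection with CG, but they depend on the geometry of the truss. Kyng and Zhang [20] show that some modest extensions of the diagonally dominant class are already as hard as general systems.

### 1.4. Contributions

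**Upper bounds.** Theorems 5.1 and 5.2 give the last column of the following table, in which logarithmic factors are omitted.

| Matrix | Nested dissection | CG | This paper |
|---|---|---|---|
| general, minor-free | $n^{\omega/2}$ | $n\kappa$ | $n\kappa^{\gamma}$ |
| positive definite, planar | $n^{\omega/2}$ | $n\kappa^{1/2}$ | $n\kappa^{\gamma/2}$ |

In both rows the dependence on $\kappa$ improves on that of CG. The new bounds improve on nested dissection for $\kappa$ below $n^{(\omega-1)/2}$ and $n^{\omega-1}$, respectively.

Typical values in two dimensions are $\kappa=n^{1/2}$ in the first row (waves) and $\kappa=n$ in the second (elliptic problems). In both cases the cost falls from $n^{3/2}$ to $n^{5/4}$ when $\omega=3$, and from $n^{1.186}$ to $n^{1.136}$ when $\omega=2.372$.

**Sharpness.** Theorem 5.4 shows that neither exponent, and neither threshold for $\kappa$, can be improved without a polynomial improvement in the solution of dense systems. This holds even on the square grid.

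**Limitations.** The sharpness result is a reduction, not an unconditional lower bound. The exponent $\gamma/2$ for all positive-definite matrices is proved only on planar graphs. We do not analyse rounding errors or report experiments, and the results do not cover three-dimensional meshes.

### 1.5. The proofs in the context of the literature

**Absorption and impedance conditions.** Preconditioning with absorption originates in [14], and Property (i) is studied for the Helmholtz equation in [15]. Impedance conditions on subdomains are due to Després [12]. The experiments in [7] and the analysis of overlapping methods in [17] show that they need less absorption than Dirichlet conditions. Randomised Schwarz methods for positive-definite problems appear in [18]. The ingredient that we believe to be new is Lemma 4.1, which shows that a random impedance interface gives a contraction for every sparse Hermitian matrix with absorption. It needs no overlap.

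**Deleting few edges to simplify a graph.** This idea is due to Baker [3] for planar graphs, and was extended to minor-free graphs through structure theory; see [10], and see [13] for weighted separators. We need a construction that runs in nearly linear time, and so give a direct proof (Lemma 3.1). It combines ball carving [4], the extraction of a clique minor from random paths [6], and a reweighting scheme modelled on that of Bonnet, Korhonen, Le, Li and Masařík [8]. The bisection in Proposition 3.2 follows Bhatt and Leighton [5].

**The positive-definite case.** For model elliptic problems, Lemma 4.4 is the familiar one-level Schwarz estimate [27]. Our algebraic proof uses the IMS localisation formula.

## 2. Coercivity and other preliminary results

### 2.1. Notation and reductions

Let $L:=\log_2(4n)$. We write $\lesssim$ for inequalities whose constants depend only on $t$, $b$ and $\omega$, and $\widetilde O$ when powers of $\log(2n\kappa)$ are also omitted.

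By Mader's theorem [23], there is an $a=a(t)$ such that every graph without a $K_t$ minor has a vertex of degree at most $a$. Removing such vertices one at a time, we direct the edges of $G$ in linear time so that at most $a$ edges leave each vertex. In particular, a subgraph with $s$ vertices has at most $as$ edges.

The matrix $\begin{pmatrix}0&A\\A^*&0\end{pmatrix}$ lives on $G$ with block size $2b$ and has the same singular values as $A$. With right-hand side $(f,0)$, the solution is $(0,A^{-1}f)$. We therefore assume from now on that **$A$ is Hermitian**, of order $N\lesssim n$. We write $A_{vw}$ for its block at the vertices $v,w$, and $u_v$ for the part of a vector $u$ at $v$.

### 2.2. Properties of matrices with absorption

Call $M$ *coercive* if there is a $\Theta\in\mathbb C$ such that $\operatorname{Re}\langle\Theta Mu,u\rangle>0$ for all $u\ne0$. This is the matrix form of the property proved for the Maxwell equations in [7, §2.3]. The matrix $A_\xi$ is coercive with $\Theta=\mathrm i$.

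**Lemma 2.1 (Inheritance of coercivity).** *The principal submatrices and Schur complements of a coercive matrix are coercive. A coercive matrix of order $m$ can be inverted in $O(m^\omega)$ operations.*

*Proof.* The claim about submatrices is immediate. With $u=(-M_{11}^{-1}M_{12}u_2,\,u_2)$, we have
$$\langle(M_{22}-M_{21}M_{11}^{-1}M_{12})u_2,u_2\rangle=\langle Mu,u\rangle,$$
which proves the claim about Schur complements. Every pivot in Strassen's recursive block inversion [26] is therefore invertible. ∎

**Lemma 2.2 (Property (i)).** *The singular values of $A_\xi^{-1}A$ lie in $[(1+\xi\kappa)^{-1},1]$.*

*Proof.* They equal $(1+\xi^2/\lambda^2)^{-1/2}$, where $\lambda$ is an eigenvalue of $A$, and $|\lambda|\ge1/\kappa$. ∎

## 3. Domain decomposition

### 3.1. Random separators

A minor-free graph with $s$ vertices may need about $\sqrt s$ vertices in any balanced separator. The next lemma shows that far fewer suffice if each edge may be cut with a small probability.

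**Lemma 3.1 (Random separators).** *Let $Y$ be a subgraph of $G$ with $s$ vertices, and let $\Delta\ge1$. In expected time $O(sL)$ one can find a vertex set $S$, an edge set $F$, and a partition of the vertices outside $S$ into clusters, such that*

*(a) each cluster has at most $(1-\frac1{2t})s$ vertices, and every edge between two clusters lies in $F$;*

*(b) $|S|\lesssim\Delta L$ and $|F|\lesssim sL/\Delta$;*

*(c) each edge lies in $F$ with probability $\lesssim L/\Delta$.*

*Proof.* *Step 1: carving.* Given vertex weights $y_v\ge0$, define the length of a path as its number of edges plus the weights of all its vertices. Let $\mu:=\ln(8s)/\Delta$.

While vertices remain, choose one, $o$, and let $d(v)$ be the least length of a path from $o$ to $v$ in the remaining graph. Draw $\rho$ from the exponential distribution with rate $\mu$. Then:

- the vertices with $d(v)\le\rho$ form a cluster;
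- the vertices with $d(v)-y_v\le\rho<d(v)$ join $S$;
- the edges from the cluster to vertices $w$ with $d(w)-y_w>\rho$ join $F$;
- the cluster and the new vertices of $S$ are removed.

The vertex $o$ is always removed, so there are at most $s$ steps. Dijkstra's algorithm, stopped at radius $\rho$, only examines edges at removed vertices. A carving therefore takes time $O(sL)$.

An edge $vw$ with $d(v)\le d(w)$ joins $F$ only if $d(v)\le\rho<d(v)+1$. Given the earlier steps, this has probability at most $\mu\Pr[\rho\ge d(v)]$, and the event $\rho\ge d(v)$ removes the edge. An edge is removed only once, so summing over the steps gives $\Pr[e\in F]\le\mu$. In the same way, $\Pr[v\in S]\le\mu y_v$.

We repeat the carving until
$$\text{all radii are at most }\Delta,\qquad |S|\le4\mu\sum_vy_v,\qquad |F|\le4\mu as.\tag{3.1}$$
By a union bound and Markov's inequality, an attempt fails with probability at most $\frac18+\frac14+\frac14$. The accepted carving thus satisfies $\Pr[e\in F]\le3\mu$.

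*Step 2: reweighting.* Start with $y^1=0$. In round $j$, compute an accepted carving of the whole of $Y$ with weights $y^j$, and output it if (a) holds.

Otherwise some cluster has more than $(1-\frac1{2t})s$ vertices. Let $T_j$ be its shortest-path tree, and let $P_j(z)$ be the path in $T_j$ from the root to $z$. Set
$$c^j_v:=\frac1s\,\#\{z\in T_j: v\in P_j(z)\},\qquad y^{j+1}:=y^j+t^4\Delta\,c^j .$$
Each path $P_j(z)$ has length at most $\Delta$, and hence at most $2\Delta$ vertices. Thus $\sum_vc^j_v\le2\Delta$, and $\sum_vy_v^j\le2t^5\Delta^2$ for $j\le t$.

If the output occurs by round $t$, then (b) follows from (3.1), and (c) holds with the bound $3t\mu$. It remains to prove that it does.

*Step 3: termination.* Suppose that $T_1,\dots,T_t$ are all constructed. They have a common vertex set $Z$ with $|Z|\ge s/2$. If $i<j$ and $P$ is a root path of $T_j$, then
$$t^4\Delta\sum_{v\in P}c_v^i\le\sum_{v\in P}y^j_v\le\Delta .$$
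Hence, for $z$ uniformly distributed in $Z$,
$$\Pr[P_i(z)\cap P\ne\emptyset]\le2\sum_{v\in P}c^i_v\le2t^{-4}.\tag{3.2}$$

Choose independent uniform points $z_{ij}=z_{ji}\in Z$, one for each pair $i\neq j$. There are fewer than $t^4/2$ pairs of paths $P_i(z_{ik})$, $P_j(z_{jl})$ with $i<j$ and $\{i,k\}\ne\{j,l\}$. The two endpoints in such a pair are independent. By (3.2), some choice of the points makes the two paths disjoint in every such pair.

For $i<j$, shorten $P_i(z_{ij})$ so that it stops just before it first meets $P_j(z_{ij})$. It still contains the root of $T_i$, because this root also lies on $P_i(z_{ik})$ for some $k\notin\{i,j\}$, and that path avoids $P_j(z_{ij})$.

For each $i$, take the union of the resulting $t-1$ paths in $T_i$. These $t$ sets are connected, pairwise disjoint and pairwise adjacent. They form a $K_t$ minor, which is a contradiction. ∎

### 3.2. The interface and the cost of elimination

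Fix $D\ge1$ and let $\phi(s):=\min\{\sqrt s,D\}$. We define a *separator step* on a subgraph with $s$ vertices as follows.

- If $s\le D^2$, apply Lemma 3.1 with $\Delta=\sqrt s$, and move one end of each edge of $F$ into $S$. No edge is deleted.
- If $s>D^2$, apply Lemma 3.1 with $\Delta=D$, and delete the edges of $F$ from $G$.

In either case the step has the following property.

**(S)** It takes expected time $O(sL)$ and returns a set of $\lesssim L\phi(s)$ vertices. The other vertices form clusters of size at most $\theta s$, with $\theta<1$ a constant, and no surviving edge joins two clusters. Given all earlier steps, each edge is deleted with probability $\lesssim L/D$.

**Proposition 3.2 (Elimination after a random cut).** *There is a number $p>0$ with $p\lesssim L^3/D$ for which the following holds. In expected time $nL^{O(1)}$ one can find an edge set $F$ and an elimination order such that*

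*(a) $\Pr[e\in F]\le p$ for every edge $e$;*

*(b) every coercive matrix $M$ living on $G-F$ can be factorised in $nD^{\omega-2}L^{O(1)}$ operations, after which $M^{-1}$ and its adjoint can be applied in $nL^{O(1)}$ operations.*

*Proof.* We use only (S), and let $F$ be the set of all deleted edges.

*Step 1: ordering a subgraph.* To order the vertices of a subgraph $Y$, apply a separator step. List the separator first and then the clusters one after another, each ordered recursively. The recursion has depth $O(L)$.

Cut the list at any position. The subgraphs in the recursion that straddle this position form a chain, and every surviving edge of $Y$ across the cut has an end in one of their separators. Therefore at most $\Lambda\phi(|Y|)$ vertices cover all such edges, where $1\le\Lambda\lesssim L^2$.

*Step 2: the dissection tree.* We build a binary tree whose nodes are triples $(X,\partial X,s)$. Here $X$ and $\partial X$ are disjoint vertex sets, $\partial X$ contains all neighbours of $X$ outside $X$ along surviving edges, $s$ is a power of two, and
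$$|X|\le s,\qquad|\partial X|\le20\Lambda\phi(s).\tag{3.3}$$
At the root, $X$ is the whole vertex set, $\partial X=\emptyset$, and $n\le s<2n$. A node with $s<(20\Lambda)^2$ is a leaf, and there we set $P_X:=X$.

At any other node, $|\partial X|\le s$. Let $Y$ have vertex set $X\cup\partial X$, and let its edges be the surviving edges with an end in $X$. Order $Y$ as in Step 1, and append dummy entries to make the numbers of entries from $X$ and from $\partial X$ both even.

Slide a window of half the total length along the list. Its first and last positions are complementary, and its number of entries from $X$ changes by at most one per move. Some window $Q$ therefore contains exactly half of the entries of each kind.

Let $S^*$ cover the edges across the two ends of $Q$, so that $|S^*|\le2\Lambda\phi(2s)\le3\Lambda\phi(s)$. Set $P_X:=X\cap S^*$, and define two children, with label $s/2$, by
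$$X_1:=(X\cap Q)\setminus S^*,\qquad\partial X_1:=S^*\cup(\partial X\cap Q),$$
$$X_2:=X\setminus(Q\cup S^*),\qquad\partial X_2:=S^*\cup(\partial X\setminus Q).$$
Each $\partial X_i$ contains the neighbours of $X_i$ outside $X_i$. Moreover $|X_i|\le s/2$ and
$$|\partial X_i|\le10\Lambda\phi(s)+1+3\Lambda\phi(s)\le14\sqrt2\,\Lambda\phi(s/2).$$
Thus (3.3) is preserved.

There are at most $2n/s$ nodes with label $s$, so the construction takes expected time $nL^{O(1)}$. The sets $X$ on one level are disjoint and not adjacent, so each edge belongs to at most one graph $Y$ per level. Each edge therefore takes part in $O(L^2)$ separator steps, which proves (a).

*Step 3: elimination.* The sets $P_X$ partition the vertices. We eliminate them from the leaves to the root; all pivot blocks are coercive by Lemma 2.1.

Eliminating the whole of $X$ changes only the block indexed by $\partial X$, to which it adds
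$$U_X:=-M_{\partial X,X}\,M_{XX}^{-1}\,M_{X,\partial X}.$$
Since $\partial X_i\subset P_X\cup\partial X$, we obtain $U_X$ from $U_{X_1}$, $U_{X_2}$ and the entries of $M$ on $P_X\cup\partial X$. This takes one inversion and two multiplications of matrices of order $\lesssim L^4\phi(s)$.

Since $\phi(s)^2\le s$ and $\phi(s)\le D$, one level of the tree costs
$$\lesssim\frac ns\big(L^4\phi(s)\big)^\omega\le nD^{\omega-2}L^{O(1)}$$
operations, and its factors have $\lesssim(n/s)\,(L^4\phi(s))^2\le nL^{8}$ entries. There are $O(L)$ levels. Forward and back substitution use each entry a bounded number of times, which proves (b). ∎

### 3.3. The Schwarz preconditioner with impedance conditions

Let $e$ be an edge directed from $v$ to $w$. Let $A_e$ be the matrix that keeps only the blocks $A_{vw}$ and $A_{wv}$ of $A$. Define the block-diagonal Hermitian matrix $W_e$ by
$$\langle W_eu,u\rangle:=\|u_v\|^2+\|A_{vw}u_w\|^2 .$$
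For an edge set $F$, put $A_F:=\sum_{e\in F}A_e$, $W_F:=\sum_{e\in F}W_e$ and $|u|_F^2:=\langle W_Fu,u\rangle$, and define
$$M_F:=A_\xi-A_F-\mathrm iW_F .$$
Thus $M_F$ replaces the coupling across each cut edge by absorption at its two ends. It lives on $G-F$, and it is coercive, since
$$-\operatorname{Im}\langle M_Fu,u\rangle=\xi\|u\|^2+|u|_F^2 .\tag{3.4}$$

Let $F_1,\dots,F_J$ be independent samples from Proposition 3.2, and choose
$$\xi:=4(a+1)p,\qquad J:=\lceil\log_4(8N)\rceil.\tag{3.5}$$
We define $B^{-1}f$ as the result of the iteration
$$x\leftarrow x+M_{F_j}^{-1}(f-A_\xi x),\qquad j=1,\dots,J,$$
started from $x=0$. With $E_F:=I-M_F^{-1}A_\xi$, we have
$$I-B^{-1}A_\xi=E_{F_J}\cdots E_{F_1}.\tag{3.6}$$
The adjoint of $B^{-1}$ is applied by running the same iteration in reverse order with the adjoint matrices.

## 4. Theory of the Schwarz methods

### 4.1. The key estimate for a random interface

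**Lemma 4.1 (Contraction in mean square).** *For every edge set $F$ and every vector $u$,*
$$\xi\|E_Fu\|^2\le|u|_F^2.\tag{4.1}$$
*If $F$ is random and contains each edge with probability at most $p$, then*
$$\mathbb E\|E_Fu\|^2\le\frac{(a+1)p}{\xi}\|u\|^2.\tag{4.2}$$

*Proof.* For an edge $e$ from $v$ to $w$,
$$\langle A_eu,u'\rangle=\langle A_{vw}u_w,u'_v\rangle+\langle u_v,A_{vw}u'_w\rangle .$$
Summing over $e\in F$ and using the Cauchy–Schwarz inequality gives $|\langle A_Fu,u'\rangle|\le|u|_F|u'|_F$. The same bound holds for $W_F$.

Let $r:=E_Fu$. Then $M_Fr=(M_F-A_\xi)u=-(A_F+\mathrm iW_F)u$, and so, by (3.4),
$$\xi\|r\|^2+|r|_F^2\le2|u|_F|r|_F\le|u|_F^2+|r|_F^2 .$$
This is (4.1).

At most $a$ edges leave each vertex, and $\sum_v\|A_{vw}u_w\|^2\le\|u_w\|^2$ because $\|A\|\le1$. Hence $\sum_e\langle W_eu,u\rangle\le(a+1)\|u\|^2$. Taking expectations in (4.1) gives (4.2). ∎

**Remark 4.2 (The role of the impedance term).** Without $W_F$ in the definition of $M_F$, coercivity gives only $\xi\|r\|\le\|A_Fu\|$. The argument would then need $\xi\gtrsim\sqrt p$ rather than $\xi\gtrsim p$, and the final exponent would be larger.

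**Theorem 4.3 (Property (ii)).** *With the choices (3.5), $\|I-B^{-1}A_\xi\|\le\frac12$ with probability at least $\frac12$.*

*Proof.* Let $E$ be the product in (3.6). By independence and (4.2), $\mathbb E\|Eu\|^2\le4^{-J}\|u\|^2$ for every $u$. Summing over an orthonormal basis, and bounding the spectral norm by the Frobenius norm, we find $\mathbb E\|E\|^2\le N4^{-J}\le\frac18$. The result follows from Markov's inequality. ∎

### 4.2. Positive-definite matrices on planar graphs

In this subsection $G$ is planar, $A$ is positive definite and $D$ is an integer. We may treat the components of $G$ separately, so we assume that $G$ is connected. Overlapping subdomains now allow a shift of order $D^{-2}$ instead of $D^{-1}$.

Let *layer* $j$ consist of the vertices at distance $j$ from a fixed vertex. For $\ell\ge0$, let the strip $\Omega_\ell$ consist of the layers with $|j-\ell D|<D$, and let $R_\ell$ be the restriction to $\Omega_\ell$. Let $\chi_\ell$ denote multiplication by
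$$\chi_\ell(j):=\cos\!\big(\tfrac\pi2(j/D-\ell)\big)\ \text{ on }\Omega_\ell,\qquad\chi_\ell(j):=0\ \text{ elsewhere}.$$
Then $\sum_\ell\chi_\ell^2=I$. With $H:=A+2D^{-2}I$, define
$$B_+^{-1}:=\sum_\ell\chi_\ell R_\ell^T\,(R_\ell HR_\ell^T)^{-1}R_\ell\chi_\ell .$$

**Lemma 4.4 (Spectral equivalence).** *In the order of Hermitian matrices, $\frac14H\le B_+\le2H$.*

*Proof.* Edges join only equal or consecutive layers, and $\sum_\ell\chi_\ell(j)\chi_\ell(j+1)=\cos\frac{\pi}{2D}$. Let $\Sigma$ be multiplication by $(-1)^j$. Then $\frac12(A-\Sigma A\Sigma)$ is the part of $A$ that couples different layers, and it has norm at most one. Therefore
$$\sum_\ell\chi_\ell H\chi_\ell=H-\Big(1-\cos\frac\pi{2D}\Big)\frac{A-\Sigma A\Sigma}{2}\le H+\frac{\pi^2}{8D^2}I\le2H.\tag{4.3}$$

Write $\|u\|_H^2:=\langle Hu,u\rangle$. By the method of Lagrange multipliers,
$$\langle B_+u,u\rangle=\min\Big\{\sum_\ell\|v_\ell\|_H^2:\ \operatorname{supp}v_\ell\subset\Omega_\ell,\ \sum_\ell\chi_\ell v_\ell=u\Big\}.$$
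The choice $v_\ell=\chi_\ell u$ and (4.3) give the upper bound.

Distinct strips whose indices have the same parity are not adjacent, and (4.3) implies $\chi_\ell H\chi_\ell\le2H$ for each $\ell$. Every admissible choice therefore satisfies
$$\|u\|_H^2\le2\sum_\ell\|\chi_\ell v_\ell\|_H^2\le4\sum_\ell\|v_\ell\|_H^2,$$
which gives the lower bound. ∎

**Lemma 4.5 (Cost of the strip solves).** *The matrix $B_+^{-1}$ can be set up deterministically in $nD^{\omega-2}L^{O(1)}$ operations, and then applied in $nL^{O(1)}$ operations.*

*Proof.* We use two results of Lipton and Tarjan [22, Lemma 2, Theorem 4 and §3]. In a vertex-weighted planar graph with $s$ vertices, one can find in linear time a separator that leaves two parts, each with at most two thirds of the weight. The separator has at most $\sqrt{8s}$ vertices. Alternatively, given a spanning tree of depth $r$, it has at most $2r+1$ vertices.

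For each subgraph $Y$ of a strip that arises in the proof of Proposition 3.2, we maintain a planar supergraph with one extra vertex $o$ of weight zero. It carries a spanning tree, rooted at $o$, of depth less than $2D$.

For the whole strip, we obtain this supergraph by contracting all earlier layers to $o$; for $\Omega_0$, we attach $o$ to layer $0$. To pass to a smaller subgraph, we contract each discarded vertex into its parent and remove repeated edges. This takes nearly linear time, preserves planarity, and does not increase the depth.

The smaller of the two separators now gives a deterministic step that satisfies (S) and deletes no edges. Proposition 3.2(b) therefore applies to each strip with $F=\emptyset$. Each vertex lies in at most two strips, and the result follows. ∎

## 5. Convergence of CG and total cost

### 5.1. Recap of the CG estimate

Consider a Hermitian positive-definite system with matrix $\mathsf H$ and solution $x^*$. Suppose that the preconditioner is Hermitian positive definite, and that the ratio of the extreme eigenvalues of the preconditioned matrix is at most $K^2$. The CG iterates starting from zero then satisfy [24, Chapters 6 and 9]
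$$\|x_m-x^*\|_{\mathsf H}\le2\Big(\frac{K-1}{K+1}\Big)^m\|x^*\|_{\mathsf H}\le2\mathrm e^{-2m/K}\|x^*\|_{\mathsf H}.\tag{5.1}$$

### 5.2. The main results

**Theorem 5.1 (General matrices on minor-free graphs).** *There is a randomised algorithm that always solves Problem 1.1 correctly and uses an expected number*
$$\widetilde O\big(n\,\kappa^{\gamma}\log(2/\epsilon)\big)$$
*of operations.*

*Proof.* Take $D:=\kappa^{1/(\omega-1)}$, so that $D^{\omega-2}=\kappa/D=\kappa^\gamma$. By Proposition 3.2, building $B^{-1}$ has expected cost $n\kappa^\gamma L^{O(1)}$. Applying $B^{-1}$ or its adjoint costs $nL^{O(1)}$, and $\xi\lesssim L^3/D$.

Suppose that the event in Theorem 4.3 occurs. By Lemma 2.2, the ratio of the extreme singular values of $B^{-1}A$ is then at most
$$K:=3(1+\xi\kappa)\lesssim L^3\kappa^\gamma .$$
Apply CG to the normal equations of $B^{-1}Ax=B^{-1}f$. With $x^*:=A^{-1}f$, (5.1) gives $\|x_m-x^*\|\le2K\mathrm e^{-2m/K}\|x^*\|$.

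After $m=\lceil\frac K2\ln(2K\kappa^2/\epsilon)\rceil$ steps, the error is at most $\epsilon\kappa^{-2}\|x^*\|\le(\epsilon/\kappa)\|f\|$. Hence
$$\|f-Ax_m\|\le(\epsilon/\kappa)\|f\|.\tag{5.2}$$
Conversely, (5.2) always implies that $\|x_m-x^*\|\le\epsilon\|f\|\le\epsilon\|x^*\|$.

We therefore run at most $m$ steps and test (5.2). If the test fails, we start again with a new preconditioner. The expected number of attempts is at most two. ∎

**Theorem 5.2 (Positive-definite matrices on planar graphs).** *If $G$ is planar and $A$ is positive definite, then Problem 1.1 can be solved deterministically in*
$$\widetilde O\big(n\,\kappa^{\gamma/2}\log(2/\epsilon)\big)$$
*operations.*

*Proof.* Take $D:=\lceil\kappa^{1/(2\omega-2)}\rceil$. By Lemma 4.5, the set-up costs $n\kappa^{\gamma/2}L^{O(1)}$.

We have $A\le H\le(1+2\kappa D^{-2})A$. By Lemma 4.4, (5.1) holds for $A$, preconditioned by $B_+^{-1}$, with $K^2=8(1+2\kappa D^{-2})\lesssim\kappa^\gamma$. Passing from the $A$-norm to the Euclidean norm loses a factor $\sqrt\kappa$, so $O(K\log(2\kappa/\epsilon))$ iterations suffice. ∎

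### 5.3. Sharpness of the exponents

A dense system of order $m$ and condition number $\kappa_0$ can be solved in about $\min\{m^2\kappa_0,\,m^\omega\}$ operations. The two bounds meet at $\kappa_0=m^{\omega-2}$. Faster algorithms are known for special distributions of the singular values [11], but we know of no polynomial improvement in general.

The next lemma writes a dense system on a grid, using the usual systolic array for a matrix–vector product. The point is that the condition number grows only by a factor $O(m)$.

**Lemma 5.3 (Embedding a dense system).** *Let $C$ be an $m\times m$ matrix with $\|C\|\le1$ and $\|C^{-1}\|\le\kappa_0$. In $O(m^2)$ operations one can construct a square matrix $\mathcal A$ such that $\mathcal A$ and $\mathcal A^*\mathcal A$ live on the $m\times m$ grid with block size $2$, and*
$$\|\mathcal A\|\le3,\qquad\|\mathcal A^{-1}\|\le4m\kappa_0 .$$
*Solving $Cz=g$ to relative error $\epsilon$ reduces to solving one system with $\mathcal A$ to relative error $\epsilon/\sqrt{2m}$.*

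*Proof.* For $1\le i,j\le m$, the unknowns are $u_{ij}$ and, when $j<m$, $v_{ij}$. Set $v_{i0}=v_{im}=0$. Let $\mathcal A$ be the matrix of the equations
$$u_{i+1,j}-u_{ij}=\alpha_{ij}\quad(i<m),\qquad\qquad v_{ij}-v_{i,j-1}-C_{ij}u_{ij}=\beta_{ij}.$$
There are $2m^2-m$ unknowns and as many equations. Assign those with index $(i,j)$ to the grid point $(i,j)$. Each equation involves one grid point or two adjacent ones, so both $\mathcal A$ and $\mathcal A^*\mathcal A$ live on the grid. The differences contribute at most $2$ to $\|\mathcal A\|$, and the terms $C_{ij}u_{ij}$ contribute at most $1$.

Let $z$ be the first row of $u$, let $\alpha_i$ be the $i$th row of $\alpha$, and let $\Pi_j$ be the projection onto the first $j$ coordinates. The $i$th row of $u$ equals $z+\sum_{i'<i}\alpha_{i'}$. Summing the second set of equations shows that the $j$th column of $v$ is
$$C\Pi_jz+q^j+r^j,\qquad q^j_i:=\sum_{i'<i}(C\Pi_j\alpha_{i'})_i,\qquad r^j_i:=\sum_{j'\le j}\beta_{ij'}.\tag{5.3}$$

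Suppose that $\|\alpha\|^2+\|\beta\|^2\le1$, where the norms are taken over all entries. Then $\|q^j\|\le\sum_{i'}\|\alpha_{i'}\|\le\sqrt m\|\alpha\|$ and $\|r^j\|\le\sqrt m\|\beta\|$, so that $\|q^j+r^j\|\le\sqrt{2m}$.

Column $m$ of $v$ vanishes, so (5.3) gives $\|z\|\le\kappa_0\sqrt{2m}$. Every row of $u$ and every column of $v$ thus has norm at most $2\kappa_0\sqrt{2m}$. Hence $\|(u,v)\|\le4m\kappa_0$, which proves that $\mathcal A$ is invertible and bounds its inverse.

Finally, take $\alpha=0$, $\beta_{im}=-g_i$, and all other $\beta_{ij}=0$. Then (5.3) gives $Cz=g$ and $\|(u,v)\|\le\sqrt{2m}\,\|z\|$, which proves the last claim. ∎

**Theorem 5.4 (Sharpness relative to dense systems).** *Let $\eta>0$. Suppose that Problem 1.1 on the square grid, with $b=2$, can be solved in $\widetilde O(n^{\omega/2-\eta}\log(2/\epsilon))$ operations in one of the following two cases:*

*(a) $\kappa=12\,n^{(\omega-1)/2}$;*

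*(b) $A$ is positive definite and $\kappa=144\,n^{\omega-1}$.*

*Then every dense system $Cz=g$ of order $m$, with $\|C\|\le1$ and $\|C^{-1}\|\le m^{\omega-2}$, can be solved to relative error $\epsilon$ in $\widetilde O\big((m^2+m^{\omega-2\eta})\log(2/\epsilon)\big)$ operations.*

*In particular, this conclusion holds for some $\eta>0$ if the exponent of $\kappa$ in Theorem 5.1 or Theorem 5.2 can be lowered.*

*Proof.* Apply Lemma 5.3 with $\kappa_0=m^{\omega-2}$ and $n=m^2$. In case (a), use the matrix $\mathcal A/3$. In case (b), use the normal equations, with matrix $\mathcal A^*\mathcal A/9$.

For the last statement, note that $1+\gamma(\omega-1)/2=\omega/2$. Any smaller exponent of $\kappa$ therefore gives (a) or (b). ∎

Theorem 5.4 is a genuine barrier when $\omega$ is the best available exponent for matrix multiplication. Any improvement in $\omega$ lowers the dense cost and the exponent $\gamma$ together.

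## 6. Two applications

### 6.1. Regularised least squares

The first application needs no assumption on the conditioning of the matrix.

**Corollary 6.1.** *Let $C$ be a rectangular matrix living on $G$, with $\|C\|\le1$, and let $0<\lambda\le1$. The minimiser of $\|Cx-g\|^2+\lambda^2\|x\|^2$ can be computed with error at most $\epsilon\|g\|$ in an expected number $n\lambda^{-\gamma}\log^{O(1)}(2n/\lambda)\log(2/\epsilon)$ of operations.*

*Proof.* The minimiser is the second component of the solution of
$$\begin{pmatrix}\lambda I&C\\C^*&-\lambda I\end{pmatrix}\begin{pmatrix}r\\x\end{pmatrix}=\begin{pmatrix}g\\0\end{pmatrix}.$$
This matrix lives on $G$ with block size $2b$, and its singular values lie in $[\lambda,\sqrt2]$. Rescale it and apply Theorem 5.1 with tolerance $\epsilon\lambda$. ∎

The corresponding bound for CG has $\lambda^{-1}$ in place of $\lambda^{-\gamma}$.

### 6.2. The Helmholtz equation in two dimensions with rough coefficients

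Consider $-\nabla\cdot(c\nabla u)-k^2\nu u=f$ in a polygon, with $k\ge1$, an impedance boundary condition, and coefficients $c,\nu$ that are only bounded and measurable. Discretise with Lagrange elements of fixed degree on a quasi-uniform triangulation. Let the mesh size be $h\lesssim1/k$, so that there are $n\sim h^{-2}$ vertices. In this subsection, constants may also depend on the domain, the degree, the shape regularity and the bounds on the coefficients.

**Corollary 6.2.** *Suppose that, for some $\sigma\ge1$, the Galerkin solution exists and satisfies $\|u_h\|_{L^2}\le\sigma k^{-1}\|f\|_{L^2}$ for all $f$. Then the assembled Galerkin system can be solved to relative error $\epsilon$ in an expected number $\widetilde O\big(n(\sigma n/k)^\gamma\log(2/\epsilon)\big)$ of operations.*

*Proof.* Assign each degree of freedom to a vertex of the smallest simplex containing its node. The Galerkin matrix then lives on the planar mesh graph, with bounded block size.

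In the nodal basis, the stiffness, mass and boundary terms have norms $\lesssim1$, $\lesssim(kh)^2$ and $\lesssim kh$, respectively. The mass matrix is spectrally equivalent to $h^2I$, so the stability assumption bounds the norm of the inverse by a multiple of $\sigma k^{-1}h^{-2}$. Now apply Theorem 5.1. ∎

With classical matrix multiplication, this is faster than nested dissection by a factor $(k/\sigma)^{1/2}$, up to logarithms, on every such mesh. The stability bound is an assumption on the discretisation; $\sigma\sim1$ is the scaling of nontrapping problems [28].

## References

1. J. Alman, R. Duan, V. Vassilevska Williams, Y. Xu, Z. Xu and R. Zhou, *More asymmetry yields faster matrix multiplication*, SODA 2025.
2. N. Alon and R. Yuster, *Matrix sparsification and nested dissection over arbitrary fields*, J. ACM 60 (2013).
3. B. S. Baker, *Approximation algorithms for NP-complete problems on planar graphs*, J. ACM 41 (1994).
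4. Y. Bartal, *Probabilistic approximation of metric spaces and its algorithmic applications*, FOCS 1996.
5. S. N. Bhatt and F. T. Leighton, *A framework for solving VLSI graph layout problems*, J. Comput. System Sci. 28 (1984).
6. P. Biswal, J. R. Lee and S. Rao, *Eigenvalue bounds, spectral partitioning, and metrical deformations via flows*, J. ACM 57 (2010).
7. M. Bonazzoli, V. Dolean, I. G. Graham, E. A. Spence and P.-H. Tournier, *Domain decomposition preconditioning for the high-frequency time-harmonic Maxwell equations with absorption*, Math. Comp. 88 (2019); arXiv:1711.03789.
8. É. Bonnet, T. Korhonen, H. Le, J. Li and T. Masařík, *Separator theorem for minor-free graphs in linear time*, preprint, 2025.
9. S. I. Daitch and D. A. Spielman, *Support-graph preconditioners for 2-dimensional trusses*, preprint, 2007.
10. E. D. Demaine, M. Hajiaghayi and K. Kawarabayashi, *Algorithmic graph minor theory: decomposition, approximation, and coloring*, FOCS 2005.
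11. M. Dereziński and J. Yang, *Solving dense linear systems faster than via preconditioning*, STOC 2024.
12. B. Després, *Méthodes de décomposition de domaine pour les problèmes de propagation d'ondes en régime harmonique*, thesis, Université Paris IX, 1991.
13. Z. Dvořák, *On weighted sublinear separators*, J. Graph Theory 100 (2022).
14. Y. A. Erlangga, C. Vuik and C. W. Oosterlee, *On a class of preconditioners for solving the Helmholtz equation*, Appl. Numer. Math. 50 (2004).
15. M. J. Gander, I. G. Graham and E. A. Spence, *Applying GMRES to the Helmholtz equation with shifted Laplacian preconditioning: what is the largest shift for which wavenumber-independent convergence is guaranteed?*, Numer. Math. 131 (2015).
16. A. George, *Nested dissection of a regular finite element mesh*, SIAM J. Numer. Anal. 10 (1973).
17. I. G. Graham, E. A. Spence and J. Zou, *Domain decomposition with local impedance conditions for the Helmholtz equation with absorption*, SIAM J. Numer. Anal. 58 (2020).
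18. M. Griebel and P. Oswald, *Greedy and randomized versions of the multiplicative Schwarz method*, Linear Algebra Appl. 437 (2012).
19. R. Kyng, R. Peng, R. Schwieterman and P. Zhang, *Incomplete nested dissection*, STOC 2018; arXiv:1805.09442.
20. R. Kyng and P. Zhang, *Hardness results for structured linear systems*, FOCS 2017.
21. R. J. Lipton, D. J. Rose and R. E. Tarjan, *Generalized nested dissection*, SIAM J. Numer. Anal. 16 (1979).
22. R. J. Lipton and R. E. Tarjan, *A separator theorem for planar graphs*, SIAM J. Appl. Math. 36 (1979).
23. W. Mader, *Homomorphieeigenschaften und mittlere Kantendichte von Graphen*, Math. Ann. 174 (1967).
24. Y. Saad, *Iterative Methods for Sparse Linear Systems*, 2nd ed., SIAM, 2003.
25. D. A. Spielman and S.-H. Teng, *Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems*, SIAM J. Matrix Anal. Appl. 35 (2014).
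26. V. Strassen, *Gaussian elimination is not optimal*, Numer. Math. 13 (1969).
27. A. Toselli and O. Widlund, *Domain Decomposition Methods: Algorithms and Theory*, Springer, 2005.
28. J. Galkowski and E. A. Spence, *Numerical analysis of the high-frequency Helmholtz equation using semiclassical analysis*, arXiv:2511.15287.
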